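\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\spoint}{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} }
\newcommand{\tpoint}[1]{\vspace{2mm}\par\noindent\refstepcounter{subsubsection}{\bf\thesubsubsection.\ #1} }
\newcommand{\parthead}[1]{\vspace{3mm}\begin{center}{\bf #1}\end{center}}
\newtheorem*{nthm}{Theorem}
\newtheorem*{nlem}{Lemma}
\newtheorem*{nprop}{Proposition}
\newtheorem*{ncor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\GG}{\mathbf G}\newcommand{\XX}{\mathcal X}\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}\newcommand{\NN}{\mathcal N}
\newcommand{\Sg}{\mathfrak S}\newcommand{\bx}{\mathfrak b}\newcommand{\pr}{\mathsf p}
\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\dist}{dist}
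\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Computation of cusp forms on reductive groups]{Polynomial-time computation of cusp forms on reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplace and Hecke eigenvalues of every cusp form on a connected reductive group over a number field can be computed to $D$ digits in time polynomial in $D$. We also give an algorithm which certifies, with exact multiplicities, every cusp form that is not CAP. For $Sp(2n,\Z)$ and the split odd orthogonal groups it finds all such forms of eigenvalue at most $T$ in time polynomial in $T$ and $D$. The model for these results is a theorem of Booker, Str\"ombergsson and Venkatesh for $PSL(2,\Z)$. No Whittaker expansion is used, so the forms need not be generic and the group need not be quasi-split.
\end{abstract}

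\maketitle

\section{Introduction}

\spoint
Cusp forms exist in abundance, but apart from lifts and forms of algebraic type almost none can be written down, and their eigenvalues are believed to be transcendental. What is known about individual forms comes from computation. Hejhal's algorithm \cite{He} for $GL(2)$, and the methods of Miller \cite{Mi}, Bian \cite{Bi} and Farmer--Koutsoliotas--Lemurell \cite{FKL} in higher rank, produce convincing numbers. They do not prove that a cusp form lies behind those numbers. Whether automorphic forms can be computed \emph{provably} was the question of a 2008 workshop at the American Institute of Mathematics (see \cite{Bo}), and Sarnak's ``approximate converse problem'' (see \cite[\S1]{Lee}) is a form of it.

On a general group there are two obstacles. Cuspidal eigenvalues are typically embedded in the continuous spectrum, so an approximate eigenfunction need not be close to a true one. Moreover, the numerical methods just mentioned rest on Fourier expansions or on functional equations of $L$-functions, and for most groups no usable version of either is known.

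\spoint \label{thm:main}
Booker, Str\"ombergsson and Venkatesh \cite{BSV} certified the first Maass forms on $PSL(2,\Z)$, and showed that its Laplace eigenvalues up to $T$ can be computed to $D$ digits in time polynomial in $T$ and $D$. Rigorous computations for congruence subgroups of $SL(2,\Z)$ followed in \cite{BS,SH,Ch}. In higher rank, the closest result we know is Lee's \cite{Lee}. It bounds the distance from a proposed unramified form on $PGL(n)$ to a true one, provided that the annihilating operator of Lindenstrauss--Venkatesh \cite{LV} does not vanish on it. It is a test of given data, and comes with no bound on running time.

Fix a connected reductive group $G$ over $\Q$; groups over number fields are included by restriction of scalars. Let $\Delta$ be the elliptic Laplacian on the group. Let $S(N,T)$ be the space spanned by the cusp forms of principal level $N$ and $\Delta$-eigenvalue at most $T$. Every cuspidal representation, normalized to be trivial on the connected split center $A_G$, meets one of these spaces. Let $z_1,\dots,z_e$ generate the center of the enveloping algebra. Full definitions are in \S\ref{sec:notation}. All algorithms are deterministic, and may depend on $G$.

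\begin{nthm}
There is an algorithm which, given positive integers $N,T,D$, runs in time $(2NTD)^{O(1)}$. It outputs explicit functions $f_1,\dots,f_r$, and an $r\times r$ matrix for $\Delta$, for each $z_i$, and for each Hecke operator of level $N$ and denominator at most $D$. These have the following properties.
\begin{enumerate}
\item[i)] One has $r\ge\dim S(N,T)$, and every eigenvalue of $\Delta$ on $S(N,T)$ is within $2^{-D}$ of an eigenvalue of the matrix for $\Delta$.
\item[ii)] If $D\ge D_0(N,T)$, then $r=\dim S(N,T)$. The $f_j$ are then within $2^{-D}$ in $L^2$ of an orthonormal basis of $S(N,T)$, and in that basis all the matrices are correct to within $2^{-D}$.
\end{enumerate}
\end{nthm}

\begin{ncor}
Fix a cuspidal representation $\pi$ of $A_G\backslash G(\A)$. Each eigenvalue of $\Delta$ or $z_i$ on $\pi$ can be computed to within $2^{-D}$ in time polynomial in $D$. Outside a finite set of primes, the eigenvalue of any unramified Hecke operator of denominator $q$ can be so computed in time polynomial in $q$ and $D$.
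\end{ncor}

\spoint \label{thm:cert}
We have no effective bound for $D_0$, so Theorem~\ref{thm:main} does not by itself prove that a given output comes from a cusp form. The next result does. Call \emph{test operators} the $z_i$ together with self-adjoint generators of the unramified Hecke algebras at the primes $p\le B$. Let $\delta_B(\pi)$ be the distance from the vector of their eigenvalues on $\pi$ to the corresponding vectors for Eisenstein series (see \S\ref{sec:test}). Recall that $\pi$ is \emph{CAP} if its Hecke eigenvalues agree at almost all primes with those of a representation induced from a cuspidal representation of a proper Levi subgroup.

\begin{nthm}
There is an algorithm which, given $N,T,B,D$, runs in time $(2NTBD)^{O(1)}$ and outputs disjoint boxes $\bx$ with sides at most $2^{-D}$, together with integers $m(\bx)\ge1$, such that:
\begin{enumerate}
\item[i)] the cuspidal eigenforms of level $N$ whose joint eigenvalue under $\Delta$ and the test operators lies in $\bx$ span a space of dimension exactly $m(\bx)$;
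\item[ii)] if $\delta_B(\pi)\ge2^{-D}$, every joint eigenvalue on $\pi\cap S(N,T)$ lies in a box.
\end{enumerate}
If $\pi$ has level $N$ and is not CAP, then $\delta_B(\pi)>0$ for all large $B$.
\end{nthm}

\noindent
Thus one algorithm eventually certifies every non-CAP cusp form on $G$.

\spoint \label{thm:classical}
For classical groups we can bound $\delta_B(\pi)$ from below. This gives the analog of the theorem of \cite{BSV} for non-CAP Siegel--Maass forms of every degree.

\begin{nthm}
Let $G$ be $Sp(2n)$ or split $SO(2n+1)$, with its standard integral structure, and let $N=1$. There is a constant $C$ such that every non-CAP $\pi$ meeting $S(1,T)$ satisfies $\delta_B(\pi)\ge(2T)^{-C}$ for $B\ge(2T)^C$. Consequently all such forms can be found and certified to $D$ digits in time $(2TD)^{O(1)}$.
\end{nthm}

\spoint
The analytic input is rapid decay of cusp forms to order $k$, with a constant of the shape $(Ck)^{Ck}$. Garland, Miller and Patnaik \cite{GMP} proved such an estimate for a fixed $K$-finite form, and applied it with $k$ growing; stronger decay for spherical forms is due to Bernstein and Kr\"otz--Opdam \cite{KO}. We need uniformity in $N$ and $T$, which is supplied in the appendix. Taking $k$ to be the number of digits required, we show in \S\ref{sec:approx} that $S(N,T)$ is exponentially close to the span of polynomially many explicit Poincar\'e series.

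In \S\ref{sec:algorithm} we cut that span down until it is almost cuspidal and almost invariant. Controlling the constant terms restores compactness, as in Lax--Phillips \cite{LP}, and this proves Theorem~\ref{thm:main}. In \S\ref{sec:cert} we exclude the remaining spectrum by Hecke operators, following the idea of \cite{LV,BSV,Lee}. We do so by running our algorithm on the Levi subgroups. That non-CAP representations can be isolated in principle was shown by Beuzart-Plessis--Liu--Zhang--Zhu \cite{BLZZ}. Theorem~\ref{thm:classical} is proved in \S\ref{sec:classical} from Arthur's classification and a variant of Brumley's effective multiplicity one argument \cite{Br}.

\spoint
We close with two limitations. The exponents in our running times are large, and we make no claim to practicality. Also, CAP forms are computed by Theorem~\ref{thm:main}, but we do not show how to certify them. There is an arithmetic obstacle here. The unramified Saito--Kurokawa representation of $PGSp(4)$ attached to an even Hecke--Maass form $f$ of level one is cuspidal if $L(\frac12,f)=0$ and residual otherwise \cite{PS,Sc}. Proving it cuspidal means proving that a central value vanishes exactly, and we know no numerical way to do that.

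\section{Notation} \label{sec:notation}

Part A concerns automorphic forms, and part B the elementary computations we shall need. The letter $C$ denotes a positive constant, not always the same, which depends only on $G$ and on choices fixed once and for all. An algorithm may contain finitely many such constants. The integer $R\ge C$ is a size parameter, and $N,T\le R$.

\parthead{A. Automorphic Forms}

\spoint
Fix an embedding $G\subset SL_m$ over $\Q$. Let $A_G$ be the identity component of the real points of the maximal $\Q$-split central torus. Let $G_\infty\subset G(\R)$ be the subgroup on which all rational characters have absolute value $1$. Then $G(\Q)$ is a lattice in
\[ \GG \ = \ A_G\backslash G(\A) \ = \ G_\infty\times G(\A_f). \]
By Mostow's theorem $G(\R)$ is self-adjoint for some inner product on $\R^m$. This is a semialgebraic condition over $\Q$, so we may choose the inner product with algebraic coefficients. Write $\|x\|\ge1$ for the operator norm of $x_\infty$. Let $K_\infty$ be the orthogonal subgroup of $G_\infty$, and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ the Lie algebra of $G_\infty$. Fix a basis $X_1,\dots,X_d$ adapted to this sum, orthonormal for $\tr(XY^*)$ and with algebraic entries. Put $\Delta=-\sum X_i^2$. We take the generators $z_i$ of the center of $U(\mathfrak g_\C)$ to be formally self-adjoint, with algebraic coefficients.

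Let $K(N)=G(\A_f)\cap(1+N\Mat_m(\widehat\Z))$ and $\XX_N=G(\Q)\backslash\GG/K(N)$. Give $K(N)$ volume $1$, and normalize the measure on $G_\infty$ by the $X_i$. Then $\XX_N$ has volume at most $R^C$. The space $S(N,T)$ is the spectral subspace of $\Delta$ for $[0,T]$ in $L^2_{\rm cusp}(\XX_N)$. It is finite-dimensional.

The \emph{denominator} of $g\in G(\A_f)$ is the least $q\ge1$ with $qg\in\Mat_m(\widehat\Z)$. It is also called the denominator of the Hecke operator
\[ H_gf(x) \ = \sum_{g'\in K(N)gK(N)/K(N)}f(xg'). \]
For a smooth vector $f\in L^2(\XX_N)$ put $\|f\|_k^2=\sum_{|w|\le k}\|wf\|^2$, where $w$ runs over words in the $X_i$. Nelson's estimate \cite[\S6]{Ne} and integration by parts give, with $C_k$ independent of $N$,
\begin{equation}\label{sobolev}
\|f\|_{2k}\le C_k\|(1+\Delta)^kf\|,\qquad \|f\|_k^2\le C_k\|f\|\,\|f\|_{2k}.
\end{equation}

\spoint
Fix a maximal $\Q$-split torus and a minimal parabolic $\Q$-subgroup $P_0$ containing it. For a simple root $\alpha$, let $P_\alpha$ be the standard maximal parabolic subgroup whose unipotent radical $U_\alpha$ contains the root space of $\alpha$. Let $A^+$ be the set of $a\in G_\infty$ in the identity component of the torus with $a^\alpha\ge1$ for all simple $\alpha$.

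We use reduction theory \cite[I.2.1--2]{MW} in the following form. There are compact sets $\CC=\CC_\infty\times\CC_f\subset\CC'$, with $\CC_fK(1)=\CC_f$, such that $\Sg=A^+\CC$ satisfies $\GG=G(\Q)\Sg$, and $G(\A_f)=P_0(\Q)\CC_f$. Putting $\GG(Y)=\{x:\|x\|\le Y,\ x_f\in\CC_f\}$, we have for $a\in A^+$
\begin{gather}
U_\alpha(\A)\,a\,\CC \ \subset \ U_\alpha(\Q)\,a\,\CC', \label{red1}\\
\|a\|\le CY^C\quad\text{if $a\,\CC'$ meets $G(\Q)\GG(Y)$.} \label{red2}
\end{gather}
We also fix an integer $\kappa\ge1$ for which $\|g\|^{-\kappa}$ is integrable on $G_\infty$.

The constant term $f_\alpha$ of $f$ along $P_\alpha$ is an iterated average of periodic functions. Indeed, choose a rational basis $Z_1,Z_2,\dots$ of the Lie algebra of $U_\alpha$ such that $Z_1,\dots,Z_i$ span the Lie algebra of a normal subgroup $U_i$. Let $f^{(i)}$ be the average of $f$ over $U_i(\Q)\backslash U_i(\A)$, with $f^{(0)}=f$. For $x_f\in\CC_f$, the function $t\mapsto f^{(i-1)}(e^{tZ_i}x)$ on $\A$ is invariant under $\Q$ and under $N'\widehat\Z$, where $N'$ is a fixed multiple of $N$. So its restriction to $\R$ has period $N'$, and
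\begin{equation}\label{periodic}
f^{(i)}(x) \ = \ \frac1{N'}\int_0^{N'}f^{(i-1)}(e^{tZ_i}x)\,dt .
\end{equation}

\spoint \label{prop:decay}
Write each $x\in\Sg$ as $ay$, with $a\in A^+$ and $y\in\CC$, and choose $\alpha$ with $a^\alpha$ largest. Make these choices measurably, and put $f^\natural(x)=f_\alpha(x)$. If there are no simple roots put $f^\natural=0$. The following estimates are proved in the appendix.

\begin{nprop}
There is an integer $c$ such that for all smooth vectors $f\in L^2(\XX_N)$ and all $k\ge1$:
\begin{enumerate}
\item[a)] $|f(x)|\le C\|x\|^C\|f\|_d$ for $x_f$ in any fixed compact set;
\item[b)] $|f(x)-f^\natural(x)|\le(2N)^{Ck}\|x\|^{-k}\|f\|_{ck}$ for $x\in\Sg$;
\item[c)] $\|\phi\|_k\le(C(T+k))^k\|\phi\|$ for $\phi\in S(N,T)$.
\end{enumerate}
\end{nprop}

\noindent
Derivatives of cusp forms are cuspidal. Hence for $\phi\in S(N,T)$, $|w|=j$ and $k\ge1$,
\begin{equation}\label{decay}
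|w\phi(x)| \ \le \ \big(R(j+k)\big)^{C(j+k)}\,\|x\|^{-k}\,\|\phi\|\qquad(x\in\Sg).
\end{equation}

\parthead{B. Elementary Computations}

\spoint \label{lem:finite}
All computations with finite adeles reduce to the next statement.

\begin{nlem}
Fix an algebraic $\Q$-subgroup $H\subset SL_m$. The classes in $q^{-1}\Mat_m(\widehat\Z)/L\Mat_m(\widehat\Z)$ which meet $H(\A_f)$ can be listed in time $(2qL)^{O(1)}$.
\end{nlem}

\begin{proof}
We may assume $q=p^j$ and $L=p^k$. Let the polynomials $h=(h_i)$ generate the ideal $I$ of $H$ in $\Q[\Mat_m]$. Since $H$ is smooth, the map $\Q[\Mat_m]/I^2\to\Q[\Mat_m]/I$ splits. So there is a polynomial map $\mathbf n$ with $\mathbf n(x)\equiv x$ modulo $I$ and $h_i\circ\mathbf n\in I^2$. On $p^{-j}\Mat_m(\Z_p)$ it satisfies
\[ |\mathbf n(x)-x|_p\le p^{C(j+1)}|h(x)|_p,\qquad |h(\mathbf n(x))|_p\le p^{C(j+1)}|h(x)|_p^2 . \]
Iterating $\mathbf n$, we see that a class meets $H(\Q_p)$ if and only if it contains an $x$ with $|h(x)|_p\le p^{-C(j+1)-k-1}$. This condition depends only on $x$ modulo $p^{O(j+k+1)}$, and is tested by exhaustion.
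\end{proof}

If $g$ has denominator $q$, the coset $gK(N)$ is determined by $g$ modulo $q^mN$. Thus there are at most $R^C$ cosets of denominator at most $R$. They can be listed, translated, and sorted into double cosets in time $R^{O(1)}$. Similarly, if $\gamma\in G(\Q)$ has denominator at most $R$ and $\|\gamma\|\le R$, then its entries are at most $R^C$; its $A_G$-component is bounded by the product formula. There are at most $R^C$ such $\gamma$, and they too can be listed by exhaustion.

\spoint \label{lem:fourier}
Consider functions depending on data of size $R$. A function of boundedly many real variables is \emph{tame} if, for every $k\ge0$, its derivatives of order $k$ are bounded by
\[ \big(R(k+1)\big)^{C(k+1)} . \]
On $\GG$ we use the same definition with words $w$. By (\ref{decay}), unit vectors of $S(N,T)$ are tame. So are fixed analytic functions on compact sets. So is the Gevrey function $b(t)=\exp(2-1/(1-t^2))$ on $(-1,1)$, extended by zero. Note that $b\ge1$ on $[-\frac12,\frac12]$.

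Tameness is preserved by derivatives, products, sums of $R^C$ terms, and composition. For the last, a $k$-th derivative of a composite is a sum of at most $(Ck)^k$ products, each of at most $k+1$ derivatives of total order at most $2k$. The same count shows that $f(x(\xi))$ is tame if $f$ is tame on $\GG$ and the matrix $x_\infty(\xi)$ has tame entries, $x_f$ being constant. Indeed, $\partial/\partial\xi_i$ acts as a combination of the $X_j$ whose coefficients are the coordinates of $x_\infty^{-1}\partial_ix_\infty$.

\begin{nlem}
Fix $j$, and let $F$ be tame on $\R^n$ with period $2$ in each variable. There is an integer $L\le R^C$ with the following properties. The Fourier series of $F$ truncated to $|\nu|_\infty\le L$ is within $2^{-R}$ of $F$ in $C^j$. The mean of $F$ over the grid of mesh $1/L$ is within $2^{-R}$ of its true mean.
\end{nlem}

\begin{proof}
Integrating by parts $k$ times gives $|\widehat F(\nu)|\le(R(k+1))^{C(k+1)}|\nu|_\infty^{-k}$. With $k=R+j+n$ we obtain $\sum_{|\nu|_\infty>L}|\nu|_\infty^j|\widehat F(\nu)|\le R^{CR}L^{-R}$. Up to a constant this bounds both errors. Take $L$ to be a large power of $R$.
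\end{proof}

A quantity is \emph{rapidly computable} if, for each $R'\ge R$, it can be computed to within $2^{-R'}$ in time $R'^{\,O(1)}$. Suppose a tame function has rapidly computable values. Then so do its derivatives of bounded order, by finite differences. By the lemma with $R'$ in place of $R$, its integral is also rapidly computable if it is periodic or supported in $[-1,1]^n$.

\section{Approximation by Poincar\'e series} \label{sec:approx}

\spoint \label{thm:approx}
The following theorem takes the place of the Whittaker expansion.

\begin{nthm}
Fix $j$. Given $N,T\le R$, one can list in time $R^{O(1)}$ tame functions $F_1,\dots,F_J$ on $\XX_N$, with $J\le R^C$, supported in $G(\Q)\GG(R^C)$, such that:
\begin{enumerate}
\item[i)] their values at points of norm and denominator $R^{O(1)}$ are rapidly computable, as are the numbers $\langle AF_a,F_{a'}\rangle$ when $A$ is a product of boundedly many $X_i$ and Hecke operators of denominator $R^{O(1)}$;
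\item[ii)] for every unit vector $\phi\in S(N,T)$ there is $\mathbf c\in\C^J$ with $|\mathbf c|\le R^C$ and $\|\sum c_aF_a-\phi\|_j\le2^{-R}$.
\end{enumerate}
\end{nthm}

\spoint
We first construct the functions. Put $\mathbf e(\xi)=\exp(\epsilon_0\sum\xi_iX_i)$. Here $\epsilon_0$ is a fixed rational number, so small that $\mathbf e$ is a chart near $[-1,1]^d$, inverted by the logarithmic series.

For $Y\ge2$ we can list a set $\NN(Y)\subset\GG(CY)$ of at most $(RY)^C$ points such that the sets $x\,\mathbf e([-\frac12,\frac12]^d)K(N)$, $x\in\NN(Y)$, cover $\GG(Y)$. To do so let $x_f$ run over $\CC_f/K(N)$, and let $x_\infty=e^Zk$. Here $Z$ runs over the relevant part of a grid in $\mathfrak p$ of mesh $Y^{-C}$, and $k$ over a fixed, sufficiently dense finite set of algebraic points of $K_\infty$.

Let $\beta(\xi)=\prod b(\xi_i)$. For $x\in\NN(Y)$ and $\nu\in\Z^d$ define $u_{x,\nu}$ on $\GG$ by
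\[ u_{x,\nu}(x\,\mathbf e(\xi)k)=\beta(\xi)\,e^{\pi i\nu\cdot\xi}\qquad(\xi\in[-1,1]^d,\ k\in K(N)), \]
and by zero elsewhere. Our functions are the Poincar\'e series
\[ F_{x,\nu}(y)=\sum_{\gamma\in G(\Q)}u_{x,\nu}(\gamma y),\qquad x\in\NN(Y),\quad|\nu|_\infty\le L, \]
where $Y$, and then $L$, are sufficiently large fixed powers of $R$.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
If $\gamma$ and $\gamma'$ both contribute at a point $y$, then $\gamma'\gamma^{-1}$ has bounded denominator and norm at most $Y^C$. So at most $Y^C$ terms contribute, and $F_{x,\nu}$ is tame. Its values are computed by the enumeration in \S\ref{lem:finite}. Unfolding $F_{a'}$ turns $\langle AF_a,F_{a'}\rangle$ into the integral of a tame, rapidly computable function supported in $[-1,1]^d$. This proves i).

For ii) put $\Phi(y)=\sum_{x\in\NN(Y)}\sum_\gamma u_{x,0}(\gamma y)^2$. Then $\Phi\ge1$ on $G(\Q)\GG(Y)$. Its derivatives of order at most $j$ are bounded by $(RY)^C$, with $C$ independent of $Y$. Fix a tame function $\vartheta:\R\to[0,1]$ which is $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$.

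The function $(1-\vartheta(\Phi))\phi$ vanishes on $G(\Q)\GG(Y)$, together with its derivatives. Any other point is represented by some $y\in\Sg$ with $\|y\|>Y$. There (\ref{decay}), with $k=R$, bounds the derivatives of order at most $j$ by $(RY)^CR^{CR}Y^{-R}$. For $R\ge C$ and $Y$ a large power of $R$, this is at most $2^{-R}$.

With this $Y$ the function $\psi=\vartheta(\Phi)\Phi^{-1}\phi$ is tame, and
\[ (\vartheta(\Phi)\phi)(y) \ = \sum_{x\in\NN(Y)}\sum_\gamma u_{x,0}(\gamma y)\cdot(u_{x,0}\psi)(\gamma y). \]
Apply Lemma~\ref{lem:fourier} to the periodic extension of $\beta(\xi)\psi(x\,\mathbf e(\xi))$, and replace $u_{x,0}\psi$ by its truncated Fourier series. The result is a combination of the $F_{x,\nu}$ with coefficients at most $R^C$. It differs from $\phi$ by at most $R^C2^{-R}$ in the norm $\|\cdot\|_j$. Running the argument with $2R$ in place of $R$ gives ii).
\end{proof}

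\spoint \label{lem:penalty}
We shall also need a computable measure of the failure of cuspidality.

\begin{nlem}
There is a nonnegative Hermitian form $\Pi$ on the smooth vectors, which depends only on their constant terms and satisfies $\Pi(f)\le R^C\|f\|_d^2$. The numbers $\Pi(F_a,F_{a'})$ are rapidly computable. For $f$ in the span of the $F_a$,
\begin{equation}\label{penalty}
\int_\Sg|f^\natural|^2\le\Pi(f)\qquad\text{and}\qquad\sum_\alpha\int_{\GG(R)}|f_\alpha|^2\le\Pi(f).
\end{equation}
\end{nlem}

\begin{proof}
By (\ref{red1}) and (\ref{red2}) there is a power $Y'\ge R$ of $R$ such that all $(F_a)_\alpha$ vanish on $\Sg\setminus\GG(Y')$. Put
\[ \Pi(f)=\sum_\alpha\sum_{x\in\NN(Y')}\int_\GG u_{x,0}^2\,|f_\alpha|^2 . \]
Then (\ref{penalty}) is immediate, and the upper bound follows from Proposition~\ref{prop:decay}a). For $f=F_a$ each $f^{(i)}$ is tame, being an average of left translates of $f$. Hence each of the boundedly many integrals (\ref{periodic}) can be replaced by a mean over a grid, after rescaling $t$. So $f_\alpha$ is tame and rapidly computable, and Lemma~\ref{lem:fourier} applies to the outer integrals.
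\end{proof}

\section{Computing the cuspidal spectrum} \label{sec:algorithm}

\spoint \label{thm:V}
Fix an integer $l\ge\max(2,d,c\kappa)$ which bounds the orders of the $z_i$. Let $A_0=\Delta$. Let $A_1,\dots,A_s$, with $s\le R^C$, be operators each of which is some $z_i$, or the real or imaginary part of a Hecke operator of denominator at most $R^C$. They preserve $S(N,T)$ and satisfy $\|A_if\|\le R^C\|f\|_l$. Write $\pr_V$ for orthogonal projection onto $V$, and put $\eta=2^{-R}$. Theorems~\ref{thm:main} and \ref{thm:cert} both rest on the following result.

\begin{nthm}
One can construct in time $R^{O(1)}$ a space $V\subset C_c^\infty(\XX_N)$ of dimension at most $R^C$. It has an orthonormal basis of rapidly computable combinations of Poincar\'e series as in \S\ref{sec:approx}. For all unit vectors $\phi\in S(N,T)$ and $f\in V$:
\begin{enumerate}
\item[i)] $\|\pr_V\phi-\phi\|_l\le\eta$;
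\item[ii)] $\|f\|_{2l}\le C(T+2)^l$ and $\langle\Delta f,f\rangle\le T+2\eta$;
\item[iii)] both left sides in (\ref{penalty}) are at most $2\eta^2$;
\item[iv)] $\|(1-\pr_V)A_if\|\le2\eta$ for $0\le i\le s$.
\end{enumerate}
\end{nthm}

\spoint
Before proving this we deduce the first result of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R=2\max(N,T,D)+C$. Output the basis of $V$ and the matrices of the compressions $\pr_VA|_V$ of the operators in question, all to within $\eta$. By i), $\pr_V$ is injective on $S(N,T)$. If $\phi\in S(N,T)$ is a unit vector with $\Delta\phi=\mu\phi$, then $\|(\pr_V\Delta-\mu)\pr_V\phi\|\le R^C\eta$. This proves the first assertion.

Now fix $N$ and $T$, and put $r_0=\dim S(N,T)$. Suppose that for a sequence $R\to\infty$ the space $V$ contains $r_0+1$ orthonormal vectors. By ii), iii) and Proposition~\ref{prop:decay}b), each such vector $f$ satisfies
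\[ \int_{\Sg\setminus\GG(Y)}|f|^2 \ \le \ C(N,T)\int_{\Sg\setminus\GG(Y)}\|x\|^{-2\kappa}\,dx+4\eta^2 \]
for every $Y$. So no mass escapes to infinity. By ii) and Rellich's theorem, the vectors converge in $L^2$ along a subsequence. The limits are orthonormal.

Taking a constant term is continuous from $L^2(\XX_N)$ to $L^2_{\rm loc}(\GG)$. By iii), the constant terms of the limits vanish on $G_\infty\times\CC_f$. They are left invariant under $P_0(\Q)$, so they vanish everywhere, and the limits are cuspidal. By ii) and lower semicontinuity, every $f$ in their span has $\sum\|X_if\|^2\le T\|f\|^2$. But some nonzero $f$ in this span is orthogonal to $S(N,T)$, and for it $\sum\|X_if\|^2>T\|f\|^2$. This contradiction shows that $\dim V=r_0$ for all large $R$.

For such $R$ the map $\pr_V:S(N,T)\to V$ is bijective, with singular values in $[1-\eta,1]$. Pull back the basis of $V$ by its unitary part. By i) and ii), the resulting orthonormal basis of $S(N,T)$ is within $R^C\eta$ of the basis of $V$ in the norm $\|\cdot\|_l$. The matrices therefore agree to within $R^C\eta\le2^{-D}$.
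\end{proof}

\begin{proof}[Proof of Corollary~\ref{thm:main}]
Choose $N,T$ so that $S(N,T)$ contains an eigenvector of $\pi$ with the given $\Delta$-eigenvalue. Only finitely many systems of eigenvalues of the $z_i$ and the unramified Hecke operators occur in $S(N,T)$. So one fixed self-adjoint combination $A$ of these operators, with coefficients in $\Q(i)$, separates them. Supply the algorithm with $N$, $T$, $D_0$, $A$, and rational intervals isolating the relevant eigenvalues of $\Delta$ and $A$. Run Theorem~\ref{thm:main} with precision a large multiple of $q+D$. The eigenvalue of $\Delta$ is read off its matrix. The others are normalized traces on the chosen eigenspace of $A$.
\end{proof}

\spoint
The rest of this section proves Theorem~\ref{thm:V}. Let $q$ be a nonnegative Hermitian form on a finite-dimensional Hilbert space $V$, and let $0<t_1<t_2$. To \emph{cut $V$ by $q$ in $[t_1,t_2]$}, choose $t$ in this interval at distance at least $(t_2-t_1)/(4\dim V+4)$ from the eigenvalues of $q$. Then pass to the span $V'$ of the eigenvectors with eigenvalue less than $t$. We have $q(v)\le t_2\|v\|^2$ on $V'$, and for $v\in V$
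\begin{gather}
\dist(v,V')^2\le q(v)/t_1, \label{cut1}\\
\dist(v,V')\le\frac{\|(A-\mu)v\|}{t_1-\mu}\quad\text{if $q(v)=\langle Av,v\rangle$ and $\mu<t_1$.} \label{cut2}
\end{gather}
In (\ref{cut2}) the symmetric operator $A$ need not preserve $V$.

Let $R_1=R^{C_1}$ and $\epsilon=2^{-R_1}$, where $C_1$ is chosen at the end. The constants $C$ below do not depend on $C_1$. Take the functions $F_a$ and the form $\Pi$ of \S\ref{sec:approx}, with $R_1$ in place of $R$ and with $j=4l$. Theorem~\ref{thm:approx}ii) implies $\dim S(N,T)\le J\le R_1^C$. Throughout, $\phi$ is a unit vector of $S(N,T)$.

\tpoint{Step 1:~Removing near dependences.}
Put $E\mathbf c=\sum c_aF_a$. Cut $\C^J$ by $\|E\mathbf c\|^2$ in $[\epsilon^2,2\epsilon^2]$. Let $V_0$ be the image under $E$ of the orthogonal complement of the result. Split the coefficient vector of $\phi$ as $\mathbf c'+\mathbf c''$, with $\mathbf c'$ in that complement. Then $\|E\mathbf c''\|\le R_1^C\epsilon$ and $\|E\mathbf c''\|_{8l}\le R_1^C$. By (\ref{sobolev}), the vector $v=E\mathbf c'\in V_0$ satisfies $\|v-\phi\|_{4l}\le R_1^C\epsilon^{1/2}$.

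\tpoint{Step 2:~Bounding derivatives.}
Cut $V_0$ by the form of $(1+\Delta)^{2l}$ in $[(T+2)^{2l},2(T+2)^{2l}]$, obtaining $V_1$. By (\ref{sobolev}), the first bound in ii) holds on $V_1$. Apply (\ref{cut2}) to the approximants of a $\Delta$-eigenbasis of $S(N,T)$. This gives $\dist(\phi,V_1)\le R_1^C\epsilon^{1/2}$ for all $\phi$. By (\ref{sobolev}) again,
\[ \|\pr_{V_1}\phi-\phi\|_l \ \le \ \epsilon_1:=R_1^C\epsilon^{1/4}. \]
For a subspace $V\subset V_1$ put $g(V)=\epsilon_1+\sup_\phi\dist(\phi,V)$. The vector $\pr_V\phi-\pr_{V_1}\phi$ lies in $V_1$ and has norm at most $g(V)$. Hence
\begin{equation}\label{linear}
\|\pr_V\phi-\phi\|_l \ \le \ R^Cg(V).
\end{equation}

\tpoint{Step 3:~Removing constant terms.}
Cut $V_1$ by $\Pi$ in $[\eta^2,2\eta^2]$. Cut the result by the form of $\Delta$ in $[T+\eta,T+2\eta]$, obtaining $V_2$. Properties ii) and iii) hold on $V_2$. Since $\phi$ is cuspidal,
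\[ \Pi(\pr_{V_1}\phi)=\Pi(\pr_{V_1}\phi-\phi)\le R_1^C\epsilon_1^2 . \]
Use (\ref{cut1}) for the first cut. For the second, use (\ref{cut2}) and (\ref{linear}) on an eigenbasis. We obtain $g(V_2)\le R_1^C\eta^{-2}\epsilon_1$.

We claim that $\dim V_2\le R^C$. It is essential that this bound does not involve $R_1$. Let $\{f_j\}$ be an orthonormal basis of $V_2$. By Proposition~\ref{prop:decay}b) and ii), the functional $f\mapsto f(x)-f^\natural(x)$ on $V_2$ has norm at most $R^C\|x\|^{-\kappa}$. The square of that norm is $\sum_j|f_j(x)-f_j^\natural(x)|^2$. Therefore
\[ \dim V_2\le\sum_j\int_\Sg|f_j|^2\le R^C\int_\Sg\|x\|^{-2\kappa}dx+2\sum_j\int_\Sg|f_j^\natural|^2\le R^C+4\eta^2\dim V_2, \]
which proves the claim.

\tpoint{Step 4:~Forcing invariance.}
Start with $V=V_2$. Cut $V$ in $[\eta^2,2\eta^2]$ by
\[ q_V(f)=\sum_{i=0}^s\|(1-\pr_V)A_if\|^2, \]
and repeat with the new $V$ until the space no longer changes. This takes at most $1+\dim V_2\le R^C$ rounds, and the final space satisfies iv).

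The vector $A_i\phi$ lies in $S(N,T)$ and has norm at most $R^C$. So in each round (\ref{linear}) gives
\[ \|(1-\pr_V)A_i\pr_V\phi\|\le\|A_i(\pr_V\phi-\phi)\|+\|(1-\pr_V)A_i\phi\|\le R^Cg(V). \]
By (\ref{cut1}), a round multiplies $g(V)$ by at most $R^C\eta^{-1}$. At the end, then,
\[ g(V) \ \le \ 2^{R^C}R_1^C\,2^{-R_1/4}. \]
For $C_1$ large, i) follows from (\ref{linear}).

\tpoint{Step 5:~Rounding.}
The matrices of all the forms used are obtained from the rapidly computable numbers of \S\ref{sec:approx}. Eigenvalues of a Hermitian matrix can be computed in time polynomial in its size and the number of digits. So can its spectral projections across a gap, if the logarithm of the inverse gap is counted among the digits. Our thresholds lie in gaps of width at least $2^{-R_1^C}$. Orthonormal bases are obtained from projections by Gram--Schmidt with pivoting. In Step 1 we also divide by singular values of $E$, but these are at least $\epsilon$.

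Thus each of the $R^C$ stages magnifies errors by at most $2^{R_1^C}$. Polynomially many guard digits therefore suffice to choose valid thresholds and pivots. They also suffice to follow the exact procedure with those choices to any prescribed polynomial number of digits. This completes the proof of Theorem~\ref{thm:V}. \qed

\section{Certification} \label{sec:cert}

\spoint \label{sec:test}
The preceding sections apply to each standard Levi subgroup $M\subset SL_m$. Fix an integer $c_0\ge1$ with two properties, for $G$ and for all these subgroups. First, for $p\nmid c_0$ the group $K(1)_p$ is hyperspecial and in good position relative to the standard Levi subgroups. Second, if a representation induced from $\sigma$ has a vector of level $N$, then $\sigma$ has a vector of level $c_0N$. The second can be arranged because $P_0(\A_f)\backslash G(\A_f)$ is compact. For a Chevalley group over $\Z$ we take $c_0=1$.

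Fix $c_1$ so that, for each $p\nmid c_0$, the spherical Hecke algebra at $p$ is generated by the $H_g$ with $g\in G(\Q_p)$ of denominator dividing $p^{c_1}$. This is possible since only finitely many unramified types occur. The \emph{test operators} $A_1,\dots,A_s$ are the $z_i$, and the real and imaginary parts of these $H_g$ for $p\le B$, $p\nmid c_0N$. Together with $A_0=\Delta$ they form a commuting self-adjoint family. Write $\chi(\pi)\in\R^s$ for the eigenvalues of the test operators on $\pi$.

Let $\sigma$ be a cuspidal representation of $A_M\backslash M(\A)$, with $M\ne G$, and let $\lambda\in(\mathfrak a_M/\mathfrak a_G)^*_\C$. Write $\chi(\sigma,\lambda)\in\C^s$ for the eigenvalues on the unramified vectors of the representation induced from $\sigma\otimes e^\lambda$. Let $\EE(N')$ be the set of these vectors, over all $M$, all $\lambda$, and all $\sigma$ of level $N'$. Using the sup norm, define
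\[ \delta_B(\pi) \ = \ \dist\big(\chi(\pi),\EE(c_0^2N)\big). \]
This is nondecreasing in $B$. We use four standard facts, in which $N,B\le R$.

\begin{enumerate}
\item[(F1)] The joint spectrum of the test operators on the orthogonal complement of the cusp forms in $L^2(\XX_N)$ lies in the closure of $\EE(c_0N)$. This follows from Langlands' spectral decomposition \cite[VI.2]{MW}.

\item[(F2)] If the $z_i$ act on a cuspidal representation by scalars bounded by $R$, then $\Delta$ has an eigenvalue at most $R^C$ on it. Indeed, if the infinitesimal character is $\nu$, the highest weight of a lowest $K_\infty$-type has norm $O(1+|\nu|)$ \cite[Ch.~6]{Vo}; now use (\ref{casimir}). In particular, only finitely many cuspidal representations have a given level and bounded infinitesimal character.

\item[(F3)] One has $\chi(\sigma,\lambda)=\Psi_M(\chi^M(\sigma),\lambda)$. Here $\chi^M$ refers to the test operators of $M$ at the same primes, with a large enough $c_1$. The map $\Psi_M$ is given by the Harish-Chandra and Satake homomorphisms from $G$ to $M$, and is compatible with induction in stages. It is a polynomial of bounded degree in its two arguments and in exponentials $p^{\langle\lambda,H\rangle}$ with $H$ bounded. Its coefficients are fixed algebraic numbers or are obtained by counting cosets, as in \S\ref{lem:finite}. For arguments bounded by $R^C$, it is rapidly computable and has Lipschitz constant at most $2^{R^C}$.

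\item[(F4)] The infinitesimal character $\nu$ determines $\lambda$ up to finitely many choices. To be explicit, let $W$ be the absolute Weyl group and $H_j$ a rational basis of $\mathfrak a_M\cap\mathfrak g$. Then $\langle\lambda,H_j\rangle$ is a root of $\prod_{w\in W}(t-\langle w\nu,H_j\rangle)$. The coefficients of this polynomial are fixed polynomials in the eigenvalues of the $z_i$. For any $z\in\C^s$, let $\Lambda_M(z)$ be the finite set of $\lambda$ whose coordinates are roots of the corresponding polynomials. Then $\lambda\in\Lambda_M(\chi(\sigma,\lambda))$. For $|z|\le R^C$, the set $\Lambda_M(z)$ is bounded by $R^C$ and rapidly computable. It is H\"older continuous in $z$, with exponent $1/|W|$ and constant $R^C$.
\end{enumerate}

\spoint \label{lem:box}
We first enclose the cuspidal spectrum in boxes, each of which contains some automorphic spectrum.

\begin{nlem}
Given $N,T,B\le R$, one can compute in time $R^{O(1)}$ disjoint open boxes $\bx\subset\R^{s+1}$ and integers $m(\bx)\ge1$. The boxes have sides at most $2^{-R}$ and centers bounded by $(2TB)^C$. Moreover:
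\begin{enumerate}
\item[i)] each joint eigenvalue of $A_0,\dots,A_s$ on $S(N,T)$ lies in a box;
\item[ii)] each box meets the joint spectrum on $L^2(\XX_N)$;
\item[iii)] if $\bx$ misses the non-cuspidal spectrum, its spectral subspace has dimension $m(\bx)$.
\end{enumerate}
\end{nlem}

\begin{proof}
Apply Theorem~\ref{thm:V} with $T+1$ and $4R+C$ in place of $T$ and $R$. Put $\theta=\eta^{1/2}$ and $A_i'=\pr_VA_i|_V$. By part ii) of that theorem, $\|A_i'\|\le(2TB)^C$. Cover the spectrum of each $A_i'$ by at most $\dim V$ disjoint rational open intervals, each meeting that spectrum. We can take them of length at most $R^C\theta$, with endpoints at distance at least $\theta$ from it. Every eigenvalue of $A_i$ on $S(N,T+1)$ is within $R^C\eta<\theta$ of the spectrum of $A_i'$, and so lies in one of the intervals.

Let $I$ be such an interval, and let $v$ be a unit eigenvector of $A_i'$ with eigenvalue $a$. Then $\|(A_i-a)v\|\le2\eta$, and $1_I$ is constant on $(a-\theta,a+\theta)$. By the spectral theorem, $\|1_I(A_i)v-1_I(A_i')v\|\le2\theta$. For a partial box $\bx=I_0\times\dots\times I_k$ put
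\[ t(\bx)=\tr\big(\pr_V\,1_{I_0}(A_0)\cdots1_{I_k}(A_k)\big|_V\big)\ \ge\ 0 . \]
By telescoping, $t(\bx)$ is within $R^C\theta$ of the trace of $1_{I_0}(A_0')\cdots1_{I_k}(A_k')$. So we can compute $t(\bx)$ to within $\frac1{10}$.

Start from the intervals $I_0\subset(-\infty,T+1]$ and add one coordinate at a time. Keep a partial box when the computed value of $t(\bx)$ exceeds $\frac12$. For each $k$ the numbers $t(\bx)$ sum to at most $\dim V$. Hence at most $3\dim V$ boxes survive each stage, and the search takes polynomial time. For a complete box let $m(\bx)$ be the integer nearest the computed value.

If a partial box contains the eigenvalues of $n$ orthonormal joint eigenvectors in $S(N,T+1)$, then $t(\bx)\ge n(1-\eta^2)\ge n-\frac1{10}$. This gives i). A surviving box has $t(\bx)>0$, which gives ii). In case iii) the spectral subspace lies in $S(N,T+1)$. If it has dimension $n$, then $n-\frac1{10}\le t(\bx)\le n$, so $m(\bx)=n$.
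\end{proof}

\spoint
We now prove Theorem~\ref{thm:cert}. Let $R=\max(N,T,B,D,C)$ and $\rho=2^{-R'}$, where $R'$ is a large power of $R$. Apply Lemma~\ref{lem:box} with parameter $R'$ to $G$. Apply it also to each proper standard Levi subgroup $M$, with level $c_0N$ and eigenvalue bound $R^C$. Drop the $\Delta$-coordinates from the centers of all the boxes. These centers are bounded by $R^C$, independently of $R'$. For a center $z$ belonging to $G$, put
\[ \mu(z) \ = \ \min\big\{|\Psi_M(y,\lambda)-z| \ : \ M\ne G,\ \ y\text{ a center for }M,\ \ \lambda\in\Lambda_M(z)\big\}, \]
an empty minimum being $\infty$. This is rapidly computable. We claim that for some $\Theta=2^{R^C}$, independent of $R'$,
\begin{gather}
\mu(z)\le\Theta\rho^{1/|W|}\quad\text{if the box of $z$ meets the non-cuspidal spectrum,} \label{test1}\\
\dist\big(z,\EE(c_0^2N)\big)\le\mu(z)+\Theta\rho. \label{test2}
\end{gather}

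For (\ref{test1}), fact (F1) gives $(\sigma,\lambda)$ of level $c_0N$ with $|\chi(\sigma,\lambda)-z|\le2\rho$. The infinitesimal character of $\sigma$ is then bounded by $R^C$. By (F2) and Lemma~\ref{lem:box}i), $\chi^M(\sigma)$ is within $\rho$ of a center $y$; this determines the eigenvalue bound used for $M$. By (F4), $\lambda$ is within $R^C\rho^{1/|W|}$ of $\Lambda_M(z)$. Now apply (F3).

For (\ref{test2}), use Lemma~\ref{lem:box}ii) and (F1) for $M$. Every center $y$ is within $2\rho$ of a vector $y'$ which comes either from a cusp form on $M$ of level $c_0N$, or from cuspidal data of level $c_0^2N$ on a smaller Levi subgroup. In both cases $\Psi_M(y',\lambda)\in\EE(c_0^2N)$, by induction in stages. Again apply (F3).

Choose $R'$ so that $\Theta\rho^{1/|W|}\le2^{-D}/10$. Compute each $\mu(z)$ to within $2^{-D}/10$, and output the boxes for which the result is at least $2^{-D}/2$. By (\ref{test1}) they miss the non-cuspidal spectrum, so assertion i) follows from Lemma~\ref{lem:box}iii). By (\ref{test2}), a box containing an eigenvalue of a representation with $\delta_B(\pi)\ge2^{-D}$ is output. This is assertion ii).

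Finally suppose that $\delta_B(\pi)=0$ for all $B$. For each $B$ choose $(\sigma_B,\lambda_B)$ with $|\chi(\sigma_B,\lambda_B)-\chi(\pi)|\le1/B$. By (F2) and (F4), along a subsequence $\sigma_B$ is a fixed $\sigma$ and $\lambda_B$ tends to a limit $\lambda$. Then $\pi$ has the Hecke eigenvalues of $(\sigma,\lambda)$ at every $p\nmid c_0N$, so it is CAP. \qed

\section{Symplectic and orthogonal groups} \label{sec:classical}

\spoint
A \emph{parameter} of degree $k$ is a multiset $\psi=\{(\tau_i,s_i)\}$, where $s_i\in\C$, $\tau_i$ is a cuspidal representation of $PGL(n_i)$ over $\Q$ of level one, and $\sum n_i=k$. Let $c_p(\psi)$ be the monic polynomial whose roots are the Satake parameters at $p$ of all the $\tau_i|\cdot|^{s_i}$. Those of $\tau_i$ have absolute value between $p^{-1/2}$ and $p^{1/2}$ \cite{JS}. Fix a constant $C_0$. Call $\psi$ \emph{$R$-bounded} if the $s_i$ and the infinitesimal characters of the $\tau_i$ are bounded by $R$, and $|\mathrm{Re}\,s_i|\le C_0$.

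For $\tau,\tau'$ occurring in $R$-bounded parameters, put $\ell(s;\tau,\tau')=L(s,\tau\times\widetilde\tau')$ if $\tau\ne\tau'$, and $\ell(s;\tau,\tau)=(s-1)L(s,\tau\times\widetilde\tau)$. These functions are entire. In any fixed vertical strip,
\begin{equation}\label{RS}
|\ell(s)|\le(R+|s|)^C,\qquad\text{and}\qquad|\ell(s)|\ge(R+|s|)^{-C}\quad\text{if }\mathrm{Re}\,s\ge1 .
\end{equation}
The first inequality is the preconvex bound \cite[\S1]{Br}. On the line $\mathrm{Re}\,s=1$ the second is due to Brumley \cite[Theorems 3 and 5]{Br}, \cite{Br2}. It extends a distance $(R+|s|)^{-C}$ to the right by Cauchy's estimate for $\ell'$. Beyond that it follows from the first, because Cauchy--Schwarz gives
\[ 2|\log L(s,\tau\times\widetilde\tau')|\le\log L(\mathrm{Re}\,s,\tau\times\widetilde\tau)+\log L(\mathrm{Re}\,s,\tau'\times\widetilde\tau'). \]

\spoint \label{lem:separation}
The next lemma makes the Jacquet--Shalika classification theorem quantitative, allowing non-unitary twists.

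\begin{nlem}
Given $k$, $C_0$ and $a>0$, there is $a'$ with the following property. Let $R\ge2$, and let $\psi,\psi'$ be $R$-bounded of degree $k$. Suppose that the coefficients of $c_p(\psi)-c_p(\psi')$ are at most $R^{-a'}$ in absolute value for all $p\le R^{a'}$. Then after reordering, $\tau_i=\tau_i'$ and $|s_i-s_i'|\le R^{-a}$ for all $i$.
\end{nlem}

\begin{proof}
We use induction on $k$. By symmetry we may assume that $s_1$ has the least real part among all the $s_i$ and $s_j'$. Put $s_0=1-s_1$. Let $\mathcal L(s)=\prod_iL(s+s_i,\tau_i\times\widetilde\tau_1)$, and let $\mathcal L^*(s)$ be the same product over $\psi'$, still twisted by $\widetilde\tau_1$. Put
\[ h(s)=\prod_{i\ne1,\ \tau_i=\tau_1}(s+s_i-1)\prod_{\tau_j'=\tau_1}(s+s_j'-1). \]
With $b$ as in \S\ref{lem:fourier} and $\widehat b(s)=\int b(t)e^{-st}dt$, consider
\[ I=\frac1{2\pi i}\int h(s)\big(\mathcal L(s)-\mathcal L^*(s)\big)\,\widehat b(s-s_0)\,X^{s-s_0}\,ds \]
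along a vertical line far to the right. Here $2\le X\le R^{a'}/3$.

The term $n^{-s}$ contributes $n^{-s_0}(h(s_0+\frac d{dt})b)(\log(X/n))$, which vanishes for $n>3X$. For $n\le3X$ the $n$-th Dirichlet coefficients of $\mathcal L$ and $\mathcal L^*$ differ by at most $n^CR^{-a'}$. Indeed, the reciprocal of each Euler factor is a fixed polynomial in $p^{-s}$, the coefficients of $c_p$, and the Satake parameters of $\widetilde\tau_1$. Hence $|I|\le(RX)^CR^{-a'}$.

Now move the line to $\mathrm{Re}\,s=\mathrm{Re}\,s_0-1$. By (\ref{RS}) the new integral is $O(R^CX^{-1})$. The function $h\mathcal L^*$ is entire, and the only possible pole of $h\mathcal L$ is a simple one at $s_0$. It contributes
\[ \widehat b(0)\prod_i\ell(1+s_i-s_1;\tau_i,\tau_1)\prod_{\tau_j'=\tau_1}(s_j'-s_1). \]
Since $\mathrm{Re}(s_i-s_1)\ge0$, the lower bound in (\ref{RS}) gives
\[ \prod_{\tau_j'=\tau_1}|s_j'-s_1| \ \le \ R^C\big(X^{-1}+X^CR^{-a'}\big). \]
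Take $X$ to be a large power of $R$, and then $a'$ larger still. The right side is less than $1$, so the product is not empty. Moreover one factor satisfies $|s_j'-s_1|\le R^{-a''}$, where $a''\le a'$ is as large as we please.

The factors of $c_p(\psi)$ and $c_p(\psi')$ belonging to $(\tau_1,s_1)$ and $(\tau_1,s_j')$ differ by at most $p^CR^{-a''}$. They are monic, so the same bound, with a larger $C$, holds for the quotients when $p\le R^{a'}$. For large $a''$ the inductive hypothesis applies to the remaining terms.
\end{proof}

\spoint
We now prove Theorem~\ref{thm:classical}. We use the following consequence of Arthur's classification \cite[Theorem 1.5.2]{Ar}, stated for level one in \cite[\S8.1]{CL}. \emph{Let $\pi$ be a level one cuspidal representation of $Sp(2n)$ or split $SO(2n+1)$. In the standard representation of the dual group, its Satake parameters and infinitesimal character are those of a parameter $\psi(\pi)$ whose exponents satisfy $s_i\in\frac12\Z$ and $|s_i|\le n$.} The results on which \cite{Ar} was conditional are supplied by the preprints \cite{AGIKMS,HD}. Theorems~\ref{thm:main} and \ref{thm:cert} do not depend on this input.

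Let $\pi$ meet $S(1,T)$. Suppose that $|\chi(\pi)-\chi(\sigma,\lambda)|\le B^{-C_2}$, where $C_2$ is a large constant and $B$ a large power of $2T$. It suffices to show that $\pi$ is CAP.

Here $M=\prod GL(n_j)\times G'$, with $G'$ of the same type as $G$, and $\sigma=\bigotimes\tau_j\otimes\sigma'$ has level one. The induced representation has parameter
\[ \psi(\sigma,\lambda)=\psi(\sigma')\cup\bigcup_j\{(\tau_j,\lambda_j),(\widetilde\tau_j,-\lambda_j)\}. \]
By the Satake isomorphism, the coefficients of $c_p$ are polynomials of bounded degree in the test operators at $p$, with coefficients at most $p^C$. So for $C_2$ large, $c_p(\psi(\pi))$ and $c_p(\psi(\sigma,\lambda))$ differ by at most $B^{-1}$ for all $p\le B$. The case $p=2$ bounds $|\mathrm{Re}\,\lambda_j|$ by a constant. The eigenvalues of the $z_i$ then show that both parameters are $R$-bounded, with $R=(2T)^C>4$.

Apply Lemma~\ref{lem:separation} with $a=1$ and $B\ge R^{a'}$. It matches the terms of $\psi(\sigma,\lambda)$ with those of $\psi(\pi)$, and matched exponents differ by less than $\frac14$. Let $\lambda^0_j$ be the element of $\frac12\Z$ nearest to $\lambda_j$. Rounding all exponents to $\frac12\Z$ leaves $\psi(\pi)$ and $\psi(\sigma')$ unchanged. It follows that $\psi(\pi)=\psi(\sigma,\lambda^0)$ exactly. A semisimple conjugacy class in $SO(2n+1,\C)$ or $Sp(2n,\C)$ is determined by its characteristic polynomial. Hence $\pi$ is CAP.

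This proves the bound on $\delta_B(\pi)$. The last assertion of the theorem follows by running Theorem~\ref{thm:cert} with $B=(2T)^C$ and with $D$ replaced by $D+\lceil C\log_2 2T\rceil$. \qed

\appendix
\section{Decay of cusp forms, uniformly in the level and eigenvalue}

Here we prove Proposition~\ref{prop:decay}. Part b) is the classical argument for rapid decay \cite[I.2.10]{MW}, with the dependence on $k$ recorded as in \cite[Appendix A]{GMP}. Part c) is a quantitative form of the analyticity of $K$-finite vectors.

\subsection{The pointwise bound}
Let $\mathcal U$ be a fixed small ball about the identity in $G_\infty$. Since $K(N)$ has volume $1$, Sobolev's inequality gives
\[ |f(x)|^2\le C\sum_{|w|\le d}\int_{x\,\mathcal UK(N)}|wf|^2 . \]
If $\gamma\in G(\Q)$ identifies two points of $x\,\mathcal UK(N)$, it has bounded denominator and norm at most $C\|x\|^C$. By \S\ref{lem:finite} there are at most $C\|x\|^C$ such $\gamma$. This proves a).

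\subsection{Approximation by the constant term}
If there are no simple roots, $\Sg$ is compact and b) follows from a). Otherwise let $x=ay$ and $\alpha$ be as in \S\ref{prop:decay}. By the choice of $\alpha$ we have $\|x\|\le C(a^\alpha)^C$. Each root in $U_\alpha$ is $\alpha$ plus a nonnegative combination of simple roots. So $Z=\Ad(x_\infty^{-1})Z_i$ has norm at most $Ca^{-\alpha}$.

The $j$-th derivative in $t$ of $f^{(i-1)}(e^{tZ_i}x)$ is an average of values $(Z^jf)(ux)$ with $u\in U_\alpha(\A)$. By (\ref{red1}) and a), it is at most $C\|x\|^C(Ca^{-\alpha})^j\|f\|_{j+d}$. A function of period $N'$ differs from its mean by at most $N'^{\,j}$ times the supremum of its $j$-th derivative. Summing over $i$ in (\ref{periodic}) gives
\[ |f(x)-f_\alpha(x)| \ \le \ C\|x\|^C\,(CNa^{-\alpha})^j\,\|f\|_{j+d}\qquad(j\ge1). \]
Taking $j$ to be a large fixed multiple of $k$ proves b).

\subsection{Derivatives of high order}
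Let $\Delta_{\mathfrak k}=-\sum_{X_i\in\mathfrak k}X_i^2$, and let $\Omega$ be the Casimir element of the trace form. Then
\begin{equation}\label{casimir}
\Delta=2\Delta_{\mathfrak k}-\Omega .
\end{equation}
These operators commute. On $S(N,T)$ we have $0\le\Delta_{\mathfrak k}\le\Delta\le T$, and so $|\Omega|\le T$.

Let $\mathcal V_t$ be the span of the cuspidal joint eigenvectors with $|\Omega|\le T$ and $\Delta_{\mathfrak k}\le t^2$. By the triangle inequality for the seminorm $(\sum_{X_i\in\mathfrak k}\|X_iv\|^2)^{1/2}$, we have $\Delta_{\mathfrak k}\le(t+C)^2$ on the $\mathfrak k$-module $\mathfrak g\otimes\mathcal V_t$. The action map from this module is $\mathfrak k$-equivariant, and $\Omega$ is central. Hence $X_i\mathcal V_t\subset\mathcal V_{t+C}$. For $v\in\mathcal V_t$, (\ref{casimir}) gives
\[ \|X_iv\|^2\le\langle\Delta v,v\rangle\le(2t^2+T)\|v\|^2 . \]
Since $S(N,T)\subset\mathcal V_{\sqrt T}$, induction gives $\|w\phi\|\le(C(\sqrt T+k))^k\|\phi\|$ for $|w|\le k$. Summing over $w$ proves c). \qed

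\end{document}
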